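# The Manin-Mumford problem for the zeros of Legendre and Jacobi polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of the Manin-Mumford conjecture in which torsion points are replaced by points whose coordinates are zeros of Legendre polynomials of arbitrary degrees. More generally, we allow any finite collection of Jacobi families with rational parameters, together with roots of unity. The zeros are viewed as integral points on a family of transcendental sets, definable in the field of multisummable series, and an upper bound for such points is compared with a lower bound for the degree of a zero. No information on Galois groups is needed. To control the algebraic part of these sets, we move the degrees of the polynomials to transcendental values and prove there a result of functional independence (Thm. 3.1).

## §1. Introduction

By a theorem of Laurent [L], the multiplicative case of the Manin-Mumford conjecture, the Zariski closure of a set of torsion points of $(\mathbb C^*)^s$ is a finite union of *torsion cosets*, that is, translates of subtori by torsion points. The zeros of the Chebyshev polynomials are real parts of roots of unity, so this theorem also describes the algebraic relations among them. One may ask for a similar description for the other classical orthogonal polynomials.

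For the Laguerre polynomials an answer was found by Binyamini, Kiro and Pila, using o-minimality and functional transcendence (their theorem is reported in [BK]). Bary-Soroker and Kadets [BK] then gave a criterion in terms of Galois groups. It covers the Hermite and Bessel polynomials, and any finite collection of Laguerre families with rational parameters. For the Legendre polynomials they obtained the statement only along a sequence of degrees indexed by the primes, and only under a conjecture of Hardy and Littlewood, by way of [CH]. The obstacle they point out is the arithmetic of these polynomials, on which the basic questions go back to Stieltjes. A proof of his conjecture on common roots has since been announced by Deng [De]; see also the recent preprints [KM], [N]. None of these results is used below.

Here we settle the Legendre case, unconditionally and for all degrees, as part of a theorem on the Jacobi polynomials $P_n^{(\alpha,\beta)}$. The proof goes as follows.

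(i) The zeros $\cos\theta$ of $P_n^{(\alpha,\beta)}$ are points where a certain phase $\Theta(n,\theta)$ is an integer. This phase makes sense for real $n$, and is definable in an o-minimal structure as a function of both variables.

(ii) With finitely many exceptions, a zero of $P_n^{(\alpha,\beta)}$ has degree $\gg n^{1/2}$ over $\mathbb Q$.

(iii) Hence a point of a variety $V$ whose coordinates are zeros of polynomials of degrees $n_1,\dots,n_r$ yields, by conjugation, many rational points on a set $Z_{\mathbf n}$ depending definably on $\mathbf n=(n_1,\dots,n_r)$. By the theorem of Pila and Wilkie [PW], $Z_{\mathbf n}$ contains a semi-algebraic arc. This comparison is the method of Pila and Zannier [PZ].

(iv) For integral $\mathbf n$ such arcs are awkward to describe, because the underlying differential equations are reducible and may even have finite monodromy. However, o-minimality shows that arcs then exist also for some $\mathbf n$ with transcendental entries. There we can show that they force $V$ to be degenerate.

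To state the result, fix a finite set $\mathcal P$ of pairs $(\alpha,\beta)$ of rational numbers $>-1$, none with $|\alpha|=|\beta|=1/2$. Call a *node* any zero of any $P_n^{(\alpha,\beta)}$ with $n\ge1$ and $(\alpha,\beta)\in\mathcal P$.

**Theorem 1.1.** *Let $\Sigma\subset\mathbb C^r\times(\mathbb C^*)^s$ be a set of points whose first $r$ coordinates are nodes and whose last $s$ coordinates are roots of unity. Then every irreducible component of the Zariski closure of $\Sigma$ has the form $L\times T$, where $T$ is a torsion coset and $L\subset\mathbb C^r$ is defined by equations of the shapes*
$$x_j=\text{a node},\qquad x_j=\pm x_l,\qquad x_j=\pm(2x_l^2-1).$$
*If $\mathcal P$ consists of a single pair, the third shape is not needed, and the minus sign is needed only if $|\alpha|=|\beta|$.*

The four excluded pairs give the Chebyshev polynomials, which are accounted for by the last $s$ coordinates. All the shapes do occur, since $P_n^{(\alpha,\beta)}(-x)=\pm P_n^{(\beta,\alpha)}(x)$ and $P_{2n}^{(\alpha,\alpha)}(x)$ is proportional to $P_n^{(\alpha,-1/2)}(2x^2-1)$. For $\alpha=\beta=0$ we obtain:

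**Corollary.** *Let $S$ be the set of zeros of all Legendre polynomials. The Zariski closure of any subset of $S^r$ is a finite union of linear varieties defined by equations $x_j=\pm x_l$ and $x_j=c$, with $c\in S$. In particular, an irreducible plane curve with infinitely many points in $S^2$ is a horizontal line, a vertical line, or one of the lines $x_1=\pm x_2$.*

We construct the phase in §2, study the semi-algebraic arcs in §3, and bound the degree of a node in §4. Theorem 1.1 is deduced in §5.

## §2. The phase of Jacobi's equation

Fix $(\alpha,\beta)\in\mathcal P$. Put $\gamma=\alpha+\beta$, $\nu=n+(\gamma+1)/2$ and $e(u)=\exp(2\pi iu)$. For real $n\ge1$, the equation
$$(1-x^2)y''+(\beta-\alpha-(\gamma+2)x)y'+n(n+\gamma+1)y=0\tag{2.1}$$
has exponent differences $|\alpha|,|\beta|,2\nu$ at $1,-1,\infty$. For integral $n$ it is satisfied by $P_n=P_n^{(\alpha,\beta)}$. With $x=\cos\theta$ and $\psi=(\sin\frac\theta2)^{\alpha+1/2}(\cos\frac\theta2)^{\beta+1/2}y$ it becomes [Sz, §4.24]
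$$\psi''+\Big(\nu^2+\frac{1/4-\alpha^2}{4\sin^2(\theta/2)}+\frac{1/4-\beta^2}{4\cos^2(\theta/2)}\Big)\psi=0.\tag{2.2}$$

*Definable* will refer to the o-minimal structure $\mathbb R_{\mathcal G}$ of van den Dries and Speissegger [DS]. It contains the restricted analytic functions, and also the following ones. Let $\rho>0$ and $\pi/2<\phi<\pi$. For $m\ge0$ let $A_m(\epsilon,u)$ be holomorphic on
$$\big(\{0<|\epsilon|<\rho,\ |\arg\epsilon|<\phi\}\cup\{|\epsilon|<\rho/(m+1)\}\big)\times\{|u|<\rho\},$$
and suppose that $\sup|A_m|$ decays exponentially in $m$. Then the real and imaginary parts of $\sum A_m$ are definable on $[0,\rho']^2$ for every $\rho'<\rho$.

**Lemma 2.1.** *Let $I=[\delta,\pi-\delta]$, where $0<\delta<\pi/2$. There are $n_0$ and a definable real function $\Theta$ on $[n_0,\infty)\times I$ such that:*

(a) *$|\Theta|\ll n$, and $\Theta(n,\cdot)$ is analytic with positive derivative;*

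(b) *$e(\Theta)=y/\bar y$, where $y$ is a solution of (2.1) which is $O(|x|^{-n-\gamma-1})$ at infinity in the lower half-plane;*

(c) *if $n$ is an integer and $P_n(\cos\theta)=0$, then $\Theta(n,\theta)\in\mathbb Z$.*

*Proof.* For $x>1$ put
$$J=\int_{-1}^1(1-u)^{n+\alpha}(1+u)^{n+\beta}(x-u)^{-n-1}du,$$
and continue $J$ to $(-1,1)$ through the lower half-plane. By Euler's integral for the hypergeometric function, $y=(1-x)^{-\alpha}(1+x)^{-\beta}J$ solves (2.1) (cf. [Sz, §4.61]), and it has the required decay. For integral $n$, Rodrigues' formula gives
$$J=2^n\int_{-1}^1(1-u)^\alpha(1+u)^\beta P_n(u)\frac{du}{x-u},$$
so $J$ is real at the zeros of $P_n$.

Write $x=(z+z^{-1})/2$ with $0<z<1$, and substitute $(1-u^2)/(2(x-u))=ze^{-\tau}$ in the first integral. The two solutions are $u_\pm=ze^{-\tau}\pm\Delta$, where $\Delta^2=(1-e^{-\tau})(1-z^2e^{-\tau})$. We get
$$J=2^nz^{n+1}\int_0^\infty e^{-(n+1)\tau}\,\Delta^{-1}\sum_\pm(1-u_\pm)^\alpha(1+u_\pm)^\beta\,d\tau .$$
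Since $(1\mp u_+)(1\mp u_-)=2ze^{-\tau}(x\mp1)$, the $u_\pm$ avoid $1$ and $-1$. So the formula continues to $z=e^{i\theta}$, for $\theta$ in a small complex neighbourhood of $I$.

Write the integrand as $e^{-\tau/\epsilon}\tau^{-1/2}G(\theta,\tau)$, where $\epsilon=1/(n-C)$ and $C$ is a large constant. The sum is even in $\Delta$. Hence, for small $\rho$, the function $G$ is holomorphic near
$$U=\{|\tau|\le2\rho\}\cup\{|\arg\tau|\le\pi/4\}.$$
It is $O(e^{-|\tau|})$ there, and $G(\theta,0)\neq0$. Now $J=2^nz^{n+1}\epsilon^{1/2}A$, where
$$A(\epsilon,\theta)=\int_0^\infty e^{-v}v^{-1/2}G(\theta,\epsilon v)\,dv.$$

Split Cauchy's integral over $\partial U$ into its upper and lower halves, to get $G=G_++G_-$. The function $G_+$ is holomorphic and bounded on
$$\{|\tau|\le\rho\}\cup\{-15\pi/16\le\arg\tau\le3\pi/16\},$$
and $G_-$ is so on the conjugate set. In the integral of $G_\pm$ turn the path to the ray $\arg v=\mp3\pi/8$, and let $A_m$ be the total contribution of $m\le|v|\le m+1$. Then $A_m$ is holomorphic for $|\arg\epsilon|<9\pi/16$ and for $|\epsilon|<\rho/(m+1)$, and it is $O(e^{-m\cos(3\pi/8)})$. Covering $I$ by finitely many short intervals, we see that $A$ is definable for small $\epsilon\ge0$ and $\theta\in I$.

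As $\epsilon\to0$ we have $A\to\sqrt\pi\,G(\theta,0)$ uniformly near $I$. So a continuous branch of $\arg A$ is definable and bounded, with bounded derivative in $\theta$. The function $\Theta=((n+1)\theta+\arg A)/\pi$ has all the required properties. ∎

We call the pair *dihedral* if $\alpha,\beta\in\frac12+\mathbb Z$. In this case the phase is elementary.

**Lemma 2.2.** *For a dihedral pair there is $R\in\mathbb Q(\nu,z)$ such that, for large $n$ and with $z=e^{i\theta}$:*

(a) *$e(\Theta)$ is a constant multiple of $z^{2\nu}R$, and $|R|=1$ on the unit circle;*

(b) *if $n$ is an integer and $P_n(\cos\theta)=0$, then $z^{2\nu}R=\pm1$;*

(c) *if $|\alpha|=|\beta|$, then $R$ is even in $z$.*

*Proof.* The operator
$$\frac d{d\theta}-\frac{2\alpha+1}4\cot\frac\theta2+\frac{2\beta+1}4\tan\frac\theta2$$
carries solutions of (2.2) to solutions of the equation with parameters $(\alpha+1,\beta+1)$ and the same $\nu$. Also, (2.2) depends on the parameters only through $\alpha^2,\beta^2$. Starting from $e^{i\nu\theta}$ at $\alpha^2=\beta^2=1/4$, we thus obtain a solution $\psi_0=z^\nu H(\nu,z)$, where $H\in\mathbb Q[\nu,z,(z^2-1)^{-1}]$ is monic in $\nu$.

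Up to a factor, $\psi_0$ is the only solution which is $O(z^\nu)$ as $z\to0$, so it corresponds to $y$. This gives (a), with $R=H(\nu,z)/H(\nu,1/z)$. It also gives (c), because (2.2) then has period $\pi$.

For large $\nu$ the solutions $\psi_0(\theta),\psi_0(-\theta)$ are independent, so they have no common zero in $(0,\pi)$. The solution attached to $P_n$ is even or odd in $\theta$, hence proportional to $\psi_0(\theta)\pm\psi_0(-\theta)$. This gives (b). ∎

It is convenient to remove the symmetries of (2.1).

**Definition 2.1.** The *reduced coordinate* of the pair is $\xi=x$ if $|\alpha|<|\beta|$, and $\xi=-x$ if $|\alpha|>|\beta|$. If $|\alpha|=|\beta|$, it is $\xi=2x^2-1$ or $\xi=1-2x^2$, according as $|\alpha|<1/2$ or $|\alpha|>1/2$. The *type* $(a,b)$ of the pair consists of the numbers $|\alpha|,|\beta|$ in the first two cases and of $|\alpha|,1/2$ in the others, ordered so that $a<b$.

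We write $e(\Theta)=f(\xi)$ locally. Then $f$ is a quotient of two independent solutions of
$$\frac{d^2y}{d\xi^2}=Q(\xi)y,\qquad 4Q=\frac{a^2-1}{(\xi-1)^2}+\frac{b^2-1}{(\xi+1)^2}+\frac{\lambda^2+1-a^2-b^2}{\xi^2-1},\tag{2.3}$$
where $\lambda=2\nu$ if $|\alpha|\ne|\beta|$, and $\lambda=\nu$ otherwise.

For a dihedral pair put $\xi=(\zeta+\zeta^{-1})/2$, with $\zeta=\pm z$ or $\pm z^2$. By Lemma 2.2,
$$\omega:=\frac{df}f=\lambda\frac{d\zeta}\zeta+\frac{dR}R,\tag{2.4}$$
where $R$ is now viewed as a rational function of $\zeta$, of degree bounded independently of $n$. By (2.3), $f$ has local degrees $2a,2b$ at $\zeta=1,-1$, and is locally injective elsewhere on $\mathbb C^*$. Therefore *$\omega$ has orders $2a-1<2b-1$ at $1,-1$, and no zeros elsewhere*. Since $2b-1>0$, the function $R$ is not a monomial.

## §3. Semi-algebraic arcs for transcendental degrees

Let $K$ be the field of germs of meromorphic functions of $t$ at a point, and let $D=d/dt$. For $1\le j\le r$ choose a pair in $\mathcal P$ and a *transcendental* real number $n_j$, so large that §2 applies and that $\lambda_j>2\deg R_j$ in the dihedral case. Let $f_j$ be the corresponding function.

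**Theorem 3.1.** *Let $k_1,\dots,k_r,\kappa_1,\dots,\kappa_s$ be holomorphic germs, algebraic over $\mathbb C(t)$, and put $g_j=e(k_j)$, $w_l=e(\kappa_l)$. Let $\xi_j$ be non-constant holomorphic germs with $f_j(\xi_j)=g_j$. Suppose that $\xi_j\ne\xi_l$ whenever $j\neq l$ have the same type. Then $\xi_1,\dots,\xi_r$ are algebraically independent over $\mathbb C(t,w_1,\dots,w_s)$.*

We work in $\Omega_{K/\mathbb C}$, where algebraic dependence of functions amounts to linear dependence of their differentials. Call a form *invariant* if both it and its exterior derivative have zero contraction with $D$. We use three facts from Ax [Ax].

(A1) The Zariski closure of the image of $(w_1,\dots,w_s)$ is a translate of a subtorus. A non-constant $w_l$ is transcendental over $\mathbb C(t)$.

(A2) If $\sum c_j\,du_j/u_j$ is exact, with $c_j\in\mathbb C$ and $u_j\in K^*$, then $\sum c_j\otimes u_j=0$ in $\mathbb C\otimes_{\mathbb Z}(K^*/\mathbb C^*)$.

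(A3) The $K$-linear relations among invariant forms are spanned by those with constant coefficients.

Note also that $dt$ cannot occur in a relation with invariant forms, as one sees by contracting with $D$. The proof has three Steps. The use of connection forms in the last one follows the approach of [CFN] and [BCFN] to Schwarzian equations.

**Step 1.** *The dihedral coordinates.*

**Proposition 3.1.** *Theorem 3.1 holds if all the pairs are dihedral.*

*Proof.* The forms
$$\eta_j=\omega_j(\zeta_j)-2\pi i\,dk_j,\qquad \eta'_l=dw_l/w_l-2\pi i\,d\kappa_l$$
are invariant. Let $F_0$ be the algebraic closure of $\mathbb C(t,w)$ in $K$. Suppose that $\zeta_1,\dots,\zeta_m$ is a minimal algebraically dependent set over $F_0$. By (A3) there is a relation $\sum_{j\le m}c_j\eta_j+\sum c'_l\eta'_l=0$ with constant coefficients and all $c_j\ne0$. By (A2) and (2.4),
$$\sum_{j\le m}\big(c_j\lambda_j\otimes\zeta_j+c_j\otimes R_j(\zeta_j)\big)+\sum_l c'_l\otimes w_l=0.\tag{3.1}$$
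Here $c_j$ and $c_j\lambda_j$ are linearly independent over $\mathbb Q$.

If $m=1$, it follows that suitable powers of $\zeta_1$ and $R_1(\zeta_1)$ are monomials in $w$, up to constants. So both functions are exponentials of algebraic functions. They are algebraically dependent, hence by (A1) multiplicatively dependent modulo constants. This is impossible, as $R_1$ is not a monomial.

If $m\ge2$, let $F$ be the algebraic closure of $F_0(\zeta_3,\dots,\zeta_m)$ in $K$. Both $\zeta_1$ and $\zeta_2$ are transcendental over $F$. Reading (3.1) modulo $F^*$, we find $N\geq1$ with $\zeta_1^N,R_1(\zeta_1)^N\in F(\zeta_2)$. A substitution $\zeta_1\mapsto\mu\zeta_1$, with $\mu^N=1$, which fixes $R_1^N$ preserves $\omega_1$. It therefore fixes $-1$, the zero of highest order, and so $\mu=1$. By Galois theory $\zeta_1\in F(\zeta_2)$, and symmetrically $\zeta_2\in F(\zeta_1)$.

Thus $\zeta_1,\zeta_2$ are related by a Möbius transformation over $F$, under which $\omega_1$ and $\omega_2$ are proportional. Since $\lambda_j>2\deg R_j$, the two residues of largest absolute value are those at $0,\infty$. So the transformation preserves $\{0,\infty\}$, and it fixes $-1$. Hence $\zeta_2=\zeta_1^{\pm1}$ and $\xi_1=\xi_2$. Comparing orders at $\pm1$ shows that the types agree, contrary to hypothesis. ∎

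**Step 2.** *Algebraic correspondences between non-dihedral equations.* We shall use twice the following remark. If (2.3) has reducible monodromy, then one of the numbers $\lambda\pm a\pm b$ is an odd integer, as one sees by multiplying the three local eigenvalues on an invariant line.

**Lemma 3.1.** *For a non-dihedral type and irrational $\lambda$, no solution $y\ne0$ of (2.3) has algebraic logarithmic derivative.*

*Proof.* Otherwise the projective monodromy group has a finite orbit on the lines of solutions. The monodromy at $\infty$ has infinite order, so the orbit consists of one or both of its fixed points. The group is irreducible, so the monodromies at $1$ and $-1$ both interchange these two points. They are then involutions, and $a,b\in\frac12+\mathbb Z$. ∎

**Lemma 3.2.** *Let $f_1,f_2$ belong to non-dihedral pairs, with $\lambda_1,\lambda_2$ transcendental. Let $\varphi$ be a non-constant algebraic function such that $f_2\circ\varphi$ is a Möbius transform of $f_1$. Then $\varphi(\xi)=\xi$ and the types agree.*

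*Proof.* In terms of the Schwarzian derivative, the hypothesis reads
$$Q_1(\xi)=Q_2(\varphi)\varphi'^2-\tfrac12\{\varphi,\xi\},\tag{3.2}$$
and it holds for every branch of $\varphi$. At a place of $\mathbb C(\xi,\varphi)$, the exponent difference times the ramification index is then the same for the two equations. Only $\infty$ has an irrational exponent difference, so $\xi$ and $\varphi$ have the same poles.

Suppose first that the two equations coincide. Then every branch at $\infty$ begins with a term $c\xi$, where $c\neq 0$. There is a quotient of solutions of the form $u(\xi)^\lambda$, where $u=\xi+O(1)$ is a Laurent series in $1/\xi$. The function $u(\varphi)^\lambda$ is a Möbius transform of it. After a suitable number of turns around $\infty$, both are multiplied by the same number of infinite order. Hence $u(\varphi)=c\,u(\xi)$. So the branch is a Laurent series, determined by $c$.

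We claim that $c^2=1$. Suppose not. By Eisenstein's theorem, the coefficients of the branch lie in a finitely generated $\mathbb Q$-algebra $\mathcal A\subset\mathbb C$, which we may take to contain $\lambda$, $1/c$ and $1/(c^2-1)$. As $\lambda$ is transcendental, Noether normalization gives, for every large integer $m$, a homomorphism from $\mathcal A$ to a number field of bounded degree which sends $\lambda$ to $m$. It preserves (3.2). Denote the images of $c,\varphi$ by $\tilde c,\tilde\varphi$.

Since the type is not dihedral, those of $a+b,a-b$ which are integers have the same parity. So we may take $m=p$ or $m=2p$, with $p$ a large prime, in such a way that no $m\pm a\pm b$ is an odd integer. The specialized equation is then irreducible, so its monodromy at $\infty$ is not scalar. It thus has a quotient of solutions
$$\tilde f=\xi^m(1+O(1/\xi))+\ell\log\xi,\qquad \ell\ne0.$$
In the field $\mathbb C((1/\xi))(\log\xi)$, the element $\tilde f\circ\tilde\varphi$ is a Möbius transform of $\tilde f$. Both are linear in $\log\xi$ with the same leading coefficient, so they differ by a constant. Hence $\tilde c^{\,m}=1$. But $\tilde c^{\,2}\neq1$, so $\tilde c$ has degree at least $p-1$. For large $p$ this is a contradiction, and the claim follows.

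The branch with $c=1$ is the identity. If $\varphi$ is not the identity, it therefore has a single branch at $\infty$, with $c=-1$, and so $\varphi=-\xi+\text{const}$. By (3.2) it permutes the poles $\pm1$ of $Q$. Hence $\varphi=-\xi$ and $a=b$, which is excluded.

In general, apply this case to $\varphi_2\circ\varphi_1^{-1}$, where $\varphi_1,\varphi_2$ are two branches of $\varphi$. We find that $\varphi$ is single-valued, and likewise its inverse. So $\varphi$ is a Möbius transformation preserving $\infty$ and $\{\pm1\}$ and matching the exponent differences. Since $a_1<b_1$ and $a_2<b_2$, the lemma follows. ∎

**Step 3.** *Proof of Theorem 3.1.* Let $\mathcal N$ be the set of non-dihedral indices. For $j\in\mathcal N$ take a Wronskian matrix of (2.3) with determinant $1$, whose first row has quotient $f_j$, and evaluate it at $\xi_j$. It has the form
$$Y_j=\begin{pmatrix}g_jy_j&y_j\\ g_jv_j-1/y_j&v_j\end{pmatrix}.$$
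Put
$$M_j=\begin{pmatrix}0&1\\Q_j(\xi_j)&0\end{pmatrix},\qquad \Omega_j=Y_j^{-1}dY_j-Y_j^{-1}M_jY_j\,d\xi_j,\qquad \eta_j=\frac{dg_j}{g_j}-2\pi i\,dk_j .$$
Then $\Omega_j$ has trace zero, vanishes on $D$, and satisfies $d\Omega_j=-\Omega_j\wedge\Omega_j$. So its entries are invariant, as is $\eta_j$.

Collect the $\Omega_j$, these $\eta_j$, and the forms $\eta_j,\eta'_l$ of Step 1 into one form $\Xi$, with values in the Lie algebra $\mathfrak{sl}_2^{\mathcal N}\oplus\mathbb C^{r+s}$. Let $\mathfrak h$ be the smallest complex subspace in which $\Xi$ takes its values. By (A3), the coefficients of $\Xi$ in a basis of $\mathfrak h$ are independent over $K$. The equation $d\Xi=-\frac12[\Xi,\Xi]$ then shows that $\mathfrak h$ is a subalgebra.

*The algebra $\mathfrak h$ projects onto each factor $\mathfrak{sl}_2$.* Otherwise the projection preserves a line. After multiplying $Y_j$ on the right by a constant matrix, the lower left entry of $\Omega_j$ vanishes. If $\sigma$ is the logarithmic derivative of the solution in the first column, this says that $d\sigma=(Q_j-\sigma^2)d\xi_j$. So $\sigma$ is algebraic over $\mathbb C(\xi_j)$, contrary to Lemma 3.1.

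*It projects onto each product of two such factors.* Suppose that this fails for the indices $1,2$. The projection is then the graph of an automorphism of $\mathfrak{sl}_2$. After multiplying $Y_2$ by a constant matrix we have $\Omega_1=\Omega_2$, and $B=Y_2Y_1^{-1}$ satisfies
$$dB=M_2B\,d\xi_2-BM_1\,d\xi_1.$$
So $B$ is algebraic over $\mathbb C(\xi_1,\xi_2)$. If $\xi_1,\xi_2$ were independent, fixing $\xi_1$ would give algebraic solutions of the second equation, contrary to Lemma 3.1. Hence $\xi_2$ and $B$ are algebraic over $\mathbb C(\xi_1)$.

The algebra $[\mathfrak h,\mathfrak h]$ has zero component in $\mathbb C^{r+s}$ and projects onto the first factor. So no nontrivial constant combination of the three coordinates of $\Omega_1$ is a combination of the $\eta$'s. Also $\eta_1\ne0$, by (A1). Thus $dt$, $\eta_1$ and these three coordinates are independent over $K$. They lie in the span of the differentials of $t,\xi_1,g_1,y_1,v_1$. So these five functions are algebraically independent, and the two spans coincide.

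Since $Y_2=BY_1$, the form $\eta_2$ lies in this span. By (A3) and the preceding remark, it is a constant multiple of $\eta_1$. So $g_2$ is algebraic over $\mathbb C(t,g_1)$. If $(b_1,b_2)$ denotes the first row of $B$, then the quotient of the first row of $Y_2$, which is a Möbius transform of $g_2$, equals
$$g_1-\frac{b_2}{y_1(b_1y_1+b_2v_1)}.$$
This forces $b_2=0$. Lemma 3.2 now shows that $\xi_1=\xi_2$ and that the types agree, contrary to hypothesis.

A subalgebra of a product of simple Lie algebras which projects onto each factor and each pair of factors is the whole product. Hence $[\mathfrak h,\mathfrak h]=\mathfrak{sl}_2^{\mathcal N}$. By (A3), the $3|\mathcal N|$ coordinates of the $\Omega_j$ are therefore independent over $K$ modulo the span $E$ of $dt$ and all the $\eta_j,\eta'_l$.

The space $E$ contains $dt$, the $dw_l$, the $dg_j$ for $j\in\mathcal N$, and the $d\xi_j$ for $j\notin\mathcal N$. Modulo $E$, the coordinates of $\Omega_j$ are combinations of $d\xi_j,dy_j,dv_j$. So the $d\xi_j$ with $j\in\mathcal N$ are independent modulo $E$. Together with Proposition 3.1, this proves the theorem. ∎

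## §4. The degree of a node

We again fix one pair in $\mathcal P$, on which implied constants may depend. Now $n$ is an integer.

**Theorem 4.1.** (a) *There is a finite set outside which every zero of every $P_n$ has degree $\gg n^{1/2}$ over $\mathbb Q$. For a non-dihedral pair the degree is $\gg n$.*

(b) *For every $\varepsilon>0$ there is $\delta>0$ such that, for all but finitely many zeros $x$, a proportion at least $1-\varepsilon$ of the conjugates of $x$ lies in $[-\cos\delta,\cos\delta]$.*

*Proof for a dihedral pair.* Let $h$ be the absolute logarithmic height, and write $x=(z+z^{-1})/2$. Lemma 2.2(b) gives $2\nu\,h(z)\ll h(z)+\log n$, so $h(z)\ll(\log n)/n$. By Bilu's theorem [Bi], the conjugates of distinct algebraic numbers of height tending to $0$ equidistribute on the unit circle. This gives (b).

If $z$ is not a root of unity, Dobrowolski's bound $h(z)\gg(\deg z)^{-3/2}$ [Do] gives (a). Let $z$ be a root of unity of order $m$, which we may suppose large. After conjugation, $\arg z\in[\pi/4,3\pi/4]$. Then $R(\nu,z)$ is a $2m$-th root of unity, and it is $1+O(1/n)$ because $H$ is monic in $\nu$. It is not $1$, since $R(\nu,\cdot)$ is non-constant, of bounded degree and defined over $\mathbb Q$. So $m\gg n$, and (a) follows. ∎

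For the rest of this section the pair is not dihedral, and $n$ is large. In the variable $X=(1-x)/2$, the polynomial $P_n$ is proportional to
$$F(X)=\sum_{j=0}^nc_jX^j,\qquad c_j=\frac{(-n)_j(n+\gamma+1)_j}{j!\,(\alpha+1)_j},$$
where $(c)_j=c(c+1)\cdots(c+j-1)$. It satisfies
$$X(1-X)F''+(\alpha+1-(\gamma+2)X)F'+n(n+\gamma+1)F=0.\tag{4.1}$$
Up to constant factors, $F(1-X)$ and $X^nF(1/X)$ are given by the same formula, with parameters $(\beta,\alpha)$ and $(-2n-\gamma-1,\beta)$ respectively.

Let $Z\subset(0,1)$ be the set of the $n$ roots of $F$. Let $q$ be a common denominator of $\alpha,\beta$, and let $S$ consist of $\infty$ and the primes dividing $q$. Extend each place $v$ of $\mathbb Q$ to $\overline{\mathbb Q}$. For $y,y'\in Z$ and $A,B\subset Z$ put
$$\|y,y'\|_v=\frac{|y-y'|_v}{\max(1,|y|_v)\max(1,|y'|_v)},\qquad e_v(y)=-\sum_{y'\ne y}\log\|y,y'\|_v,$$
$$\langle A,B\rangle_v=-\frac1{|A||B|}\sum_{y\in A,\ y'\in B,\ y\ne y'}\log\|y,y'\|_v.$$
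These quantities are non-negative. If $A,B$ are Galois stable, the product formula gives
$$\sum_v\langle A,B\rangle_v=\frac1{|A||B|}\sum_{y\in A,\ y'\in B,\ y\neq y'}(h(y)+h(y')).\tag{4.2}$$

We shall see that the roots form clusters at many primes of size about $n$, that a small Galois orbit cannot take part in enough clusters, and that this contradicts (4.2).

**Step 1.** *Local upper bounds.* Let $c\in q^{-1}\mathbb Z$, with $|c|\ll n$, $k\le2n$ and $(c)_k\ne0$. Then $(c)_k$ is a $p$-adic unit for $p>Cn$, with a suitable constant $C$. If $p\le Cn$ and $c$ is $p$-integral, counting multiples of the powers of $p$ gives
$$\log|(c)_k|_p=-\frac{k\log p}{p-1}+O(\log n).\tag{4.3}$$
If $c$ is not $p$-integral, then $|(c)_k|_p=|c|_p^k$.

**Lemma 4.1.** *Let $y\in Z$. Then $e_v(y)\ll n$ for $v\in S$, $e_p(y)\ll\log n$ for $p\notin S$, and $e_p(y)=0$ for $p>Cn$. Consequently $h(y)\ll1$.*

*Proof.* Let $F_1=F/c_n=\sum a_jX^j$. Put $m_k=(\alpha+1)_k/(\gamma+2)_k$ and $F_2=\sum_ja_j\sum_{k<j}m_kX^{j-1-k}$. The $m_k$ are the moments of the normalized weight, so $F_2(y)/F_1'(y)$ is the Christoffel number at $y$. The formula [Sz, (15.3.1)] for this number reads
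$$y(1-y)F_1'(y)F_2(y)=\Lambda:=\frac{n!\,(\alpha+1)_n(\beta+1)_n}{(\gamma+2)_{2n-1}(n+\gamma+1)_n}.$$
If $|y|_p\le1$, then $|F_1'(y)|_p=e^{-e_p(y)}\max_j|a_j|_p$, and hence
$$e_p(y)\le2\log\max_j|a_j|_p+\log\max_{k<n}|m_k|_p-\log|\Lambda|_p.$$
For $p\notin S$, the main terms of (4.3) cancel up to $O(1)$ in each of $a_j$, $m_k$ and $\Lambda$. For $p\mid q$ every term is $O(n)$. This gives the stated bounds.

The identity is a congruence modulo $F_1$ with coefficients rational in the parameters. So it holds also for the parameters $(-2n-\gamma-1,\beta)$, where no denominator vanishes and $\Lambda\ne0$. This treats the case $|y|_p>1$.

At $\infty$, we have $\sum1/y=-c_1\ll n^2$, and similarly for $1-y$. So the coefficient in (2.2) is $O(n^2)$ between the extreme zeros. By Sturm's comparison theorem, the angles $0<\theta_1<\dots<\theta_n<\pi$ of the zeros satisfy
$$\theta_1\gg1/n,\qquad\theta_{j+1}-\theta_j\gg1/n,\qquad\pi-\theta_n\gg1/n.\tag{4.4}$$
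Hence $|y_j-y_l|\ge\sin^2((\theta_j-\theta_l)/2)\gg(j-l)^2/n^2$, and $e_\infty(y)\ll n$.

Finally $\sum_ve_v(y)\ll n$, by Chebyshev's bound for primes. Applying (4.2) to the Galois orbit of $y$ and to $Z$ gives $h(y)\ll1$. ∎

**Lemma 4.2.** *Let $v\in S$ and $\varepsilon>0$. There is $\rho\in(0,1)$ such that, for large $n$ and all $y\in Z$,*
$$\sum_{y'\ne y}\log^+\frac\rho{\|y,y'\|_v}\le\varepsilon n.$$

*Proof.* For $v=\infty$ the sum is $\ll n\sqrt\rho$, by the spacing just proved.

Let $v=p$ divide $q$, and let $\sigma(y)$ be the chordal distance from $y$ to $\{0,1,\infty\}$. For each of the three sets of parameters above, (4.3) gives $|c_j|_p\le n^{C_1}C_1^j$ for some constant $C_1$. By the Newton polygon, $\sigma(y)\ge n^{-O(1)}$ for all roots, and $\sigma(y)\gg1$ for all but $O(\log n)$ of them.

Moreover $\|y,y'\|_p\gg\sigma(y)$ for $y'\neq y$. To see this we may assume $|y|_p\le1$. Put $X=y+\sigma'u$ with $|\sigma'|_p=\sigma(y)$. Then (4.1) expresses $F_{uu}$ in terms of $F_u$ and $F$, by means of power series in $u$ whose coefficients are bounded independently of $n$. So the $k$-th Taylor coefficient of $F$ at $u=0$ is at most $C_2^k$ times the first in absolute value. Hence $F$ has no other zero in a disc of fixed radius about $u=0$.

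For small $\rho$ the sum therefore has $O(\log n)$ nonzero terms, each of which is $O(\log n)$. ∎

**Step 2.** *Primes comparable with $n$.* Arguments of the following kind are classical for the Legendre polynomials; see [W], [CH].

**Lemma 4.3.** *There is $c_0>0$ such that $\sum_{p\notin S}\langle Z,Z\rangle_p\ge c_0$ for large $n$.*

*Proof.* Choose a sign and consider primes $p\equiv\pm1\pmod q$. Let $a',b'\in(0,1]$ be congruent to $\pm\alpha,\pm\beta$ modulo $1$. For an integer $j$, the prime $p$ divides $\alpha+j$ exactly when $j\equiv a'p-\alpha\pmod p$. It divides $\gamma+j$ exactly when $j\equiv(a'+b')p-\gamma\pmod p$.

Suppose $a'\ne b'$. By the symmetry $X\mapsto1-X$ we may assume $a'<b'$. Let $n/p$ lie in a fixed compact subinterval of $(a',b')$, and put $m=a'p-\alpha$. Then $c_j$ is a unit for $j<m$, the coefficient $c_m$ has valuation $-1$, and no coefficient has smaller valuation. So $m$ roots have valuation $1/m$.

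Suppose $a'=b'$. As the pair is not dihedral, we can choose the sign so that $a'>1/2$. Let $n/p$ lie in a fixed compact subinterval of $(a'-\frac12,2a'-1)$, and put $j_1=(2a'-1)p-\gamma-n$. Then $c_j$ is a unit for $j<j_1$, and has valuation $1$ for $j\ge j_1$. So $m=n-j_1+1$ roots have valuation $-1/m$.

In both cases $m\gg n$ and $n^2\langle Z,Z\rangle_p\ge(m-1)\log p$. The prime number theorem for progressions completes the proof. ∎

**Lemma 4.4.** *For every $A\ge1$ there is a nonzero $\Phi\in\mathbb Z[X]$ with the following property. If $n$ is large, $p>n/A$, and $y\in Z$ has $e_p(y)>0$, then $|y|_p>1$ or $|\Phi(y)|_p<1$.*

*Proof.* We include $X(1-X)$ as a factor of $\Phi$, so we may assume that $y$ has a finite reduction $\bar y\ne0,1$. Scale $F$ to be primitive at $p$. Its reduction $\bar F$ has $\bar y$ as a root of multiplicity $m\ge2$. By (4.1) we have $m(m-1)\equiv0\pmod p$, so $X^p-\bar y^p$ divides $\bar F$. Writing
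$$\bar F=\sum_{0\le l<p}X^lG_l(X^p),$$
we get $G_l(\bar y)^p=G_l(\bar y^p)=0$ for every $l$.

Choose $l$ with $G_l\ne0$. Its degree is less than $A$, and the successive quotients of its coefficients come from
$$\frac{c_{j+p}}{c_j}=\frac{(j-n)_p\,(j+n+\gamma+1)_p}{(j+1)_p\,(j+\alpha+1)_p}.$$
Each of the four symbols has exactly one factor divisible by $p$. This factor is $pc'$ with $c'\in q^{-1}\mathbb Z$ and $0<|c'|\ll A$. The other factors have product $\equiv-1\pmod p$. So the quotient is a unit, congruent to one of finitely many rational numbers which are independent of $n$ and $p$. Thus $G_l$ is proportional to the reduction of one of finitely many polynomials in $\mathbb Q[X]$ with constant term $1$. We include integral multiples of all of these as factors of $\Phi$. ∎

**Step 3.** *Proof of Theorem 4.1 for a non-dihedral pair.* Let $O\subset Z$ be the Galois orbit of $y$, of size $d$. We may assume $d\le n/2$. Put
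$$\mathcal E_v=\langle O,O\rangle_v+\langle Z,Z\rangle_v-2\langle O,Z\rangle_v.$$
If $\bar h$ is the mean height on $Z$, then (4.2) gives
$$\sum_v\mathcal E_v=-\frac{2h(y)}d-\frac{2\bar h}n+\frac{4h(y)}n\le0.\tag{4.5}$$

For $v\in S$ we bound $\mathcal E_v$ from below by regularizing the kernel, in the manner of [FR]. Take $\varepsilon,\rho$ as in Lemma 4.2. At a finite place use $\min(-\log\|y,y'\|_v,-\log\rho)$. This is positive semidefinite, being an integral of indicator functions of equivalence relations. At $\infty$ use $k(|y-y'|)$, where $k$ is $\log^+(1/u)$ for $u\ge\rho$ and is continued to $[0,\rho]$ by its tangent line. This is positive semidefinite by Pólya's criterion, since $k$ is convex and decreases to $0$.

In both cases the new kernel is at most $1-\log\rho$ on the diagonal. Off the diagonal it lies below the old one, by at most $\log^+(\rho/\|y,y'\|_v)$. Applying it to the difference of the uniform probability measures on $O$ and $Z$, we get
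$$\mathcal E_v\ge-\frac{1-\log\rho}d-2\varepsilon.$$
So there is $d_0$ such that $\sum_{v\in S}\mathcal E_v\ge-c_0/2$ whenever $d\ge d_0$ and $n$ is large. The roots with $d<d_0$ form a finite set, by Lemma 4.1 and Northcott's theorem. For the others, (4.5) and Lemma 4.3 give
$$\sum_{p\notin S}\langle O,Z\rangle_p\ge c_0/4.$$

By Lemma 4.1 each term is $\ll(\log n)/n$. So the primes $p\le n/A$ contribute $\ll1/A$, and we fix $A$ so that they contribute at most $c_0/8$. Take $\Phi$ from Lemma 4.4 and discard its finitely many roots. Let $\Psi\in\mathbb Z[X]$ be the minimal polynomial of $y$.

Every prime $p>n/A$ with $\langle O,Z\rangle_p>0$ divides the leading coefficient of $\Psi$ or the resultant of $\Psi$ and $\Phi$. These are nonzero integers whose logarithmic size is $\ll d(1+h(y))\ll d$. Such primes therefore contribute $\ll d/n$ in all. We conclude that $d\gg n$, which is (a).

By (4.4), only $O(\delta n)$ zeros of $P_n$ lie outside $[-\cos\delta,\cos\delta]$. So (b) follows from (a). ∎

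## §5. Manin-Mumford for nodes

For a real set $Z$, let $Z^{\rm alg}$ be the union of its connected semi-algebraic subsets of positive dimension. We use the counting theorem in the following form [PW, Thm. 1.10]. *Given a definable family $(Z_{\mathbf n})$ and $\varepsilon>0$, there is a definable family of sets $W_{\mathbf n}\subset Z_{\mathbf n}^{\rm alg}$ such that $Z_{\mathbf n}\setminus W_{\mathbf n}$ has $O(N^\varepsilon)$ rational points of height at most $N$, uniformly in $\mathbf n$.*

*Proof of Theorem 1.1.* After splitting $\Sigma$ into finitely many parts, we may assume that each of the first $r$ coordinates belongs to a fixed pair in $\mathcal P$. Let $\Pi$ be the finite map which replaces each $x_j$ by its reduced coordinate $\xi_j$. Call *special* the image under $\Pi$ of a point whose coordinates are nodes of these pairs and roots of unity.

**Claim.** *An irreducible variety $V\subset\mathbb C^r\times(\mathbb C^*)^s$ with a dense set of special points is the product of a torsion coset and a linear variety defined by equations $\xi_j=\text{const}$ and $\xi_j=\xi_l$, the latter only for $j,l$ of the same type.*

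The Claim implies the theorem. Indeed, a component of the closure of $\Sigma$ is a component of $\Pi^{-1}(V)$ for such a $V$. Two quadratic reduced coordinates of the same type are given by the same formula, so these components have the stated form.

We prove the Claim by induction on $r+s$, and may assume $\dim V>0$. If one of the listed equations holds on $V$, or if $V$ is a union of lines parallel to the $\xi_j$-axis, we omit $\xi_j$ and apply induction. If $V$ is stable under a subtorus of positive dimension, we pass to the quotient. Suppose that none of this happens; we shall reach a contradiction.

Fix equations for $V$, and view them as Laurent polynomials in the last coordinates $w$. Suppose that $V$ contains $\{\xi\}\times wH$, with $H$ a subtorus. Consider those quotients of monomials in the equations which are trivial on $H$, and let $H'\supset H$ be the identity component of their common kernel. By independence of characters, $V$ contains $\{\xi\}\times wH'$. There are only finitely many possible $H'$.

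It follows that there is a dense open set $V^0\subset V$ such that:

- no point of $V^0$ lies on a line in $V$ parallel to a $\xi_j$-axis;
- no point of $V^0$ lies on a set $\{\xi\}\times wH\subset V$ with $\dim H>0$;
- $\xi_j\neq\xi_l$ on $V^0$ whenever $j\ne l$ have the same type.

We may take $V$ and $V^0$ to be defined over a number field $k$. Choose $\delta$ by Theorem 4.1(b), for all the pairs, with $\varepsilon=1/(2(r+1)[k:\mathbb Q])$. For real $n_1,\dots,n_r\ge n_0$ let $Z_{\mathbf n}$ be the set of points
$$(\Theta_1(n_1,\theta_1),\dots,\Theta_r(n_r,\theta_r),\kappa_1,\dots,\kappa_s)$$
with $\theta_j\in[\delta,\pi-\delta]$, $\kappa_l\in[0,1]$ and
$$\Pi(\cos\theta_1,\dots,\cos\theta_r,e(\kappa_1),\dots,e(\kappa_s))\in V^0.$$
By Lemma 2.1 this is a definable family. Take $W_{\mathbf n}$ from the counting theorem, with exponent $1/3$.

No $\xi_j$ is constant on $V$. So there is a sequence of distinct special points $\Pi(x,w)\in V^0$ in which each $x_j$ eventually leaves every finite set. Let $x_j$ be a zero of the polynomial of degree $n_j$, so that every $n_j\to\infty$. Let $N$ be the maximum of the $n_j$ and of the orders of the $w_l$; then $N\to\infty$.

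By Theorem 4.1(a), the point $(x,w)$ has $\gg N^{1/2}$ conjugates over $k$. By the choice of $\delta$, at least half of them have all $x_j$ in $[-\cos\delta,\cos\delta]$. By Lemma 2.1, these give distinct rational points of $Z_{\mathbf n}$, of height $\ll N$. Hence $W_{\mathbf n}\ne\emptyset$ far enough along the sequence.

Thus, if $r\geq1$, the definable set $\{\mathbf n:W_{\mathbf n}\neq\emptyset\}$ contains points with $\min n_j$ arbitrarily large. By definable choice and the monotonicity theorem, it contains a continuous path along which every $n_j$ increases strictly to infinity. All but countably many points of this path have only transcendental coordinates. Fix such a point $\mathbf n$, large enough for §3. (If $r=0$ there is no parameter to choose.)

The set $Z_{\mathbf n}$ contains a non-constant analytic arc $(k_1(t),\dots,k_r(t),\kappa_1(t),\dots,\kappa_s(t))$ whose coordinates are algebraic functions. By Lemma 2.1(a), it comes from a non-constant analytic arc $(\xi(t),w(t))$ in $V^0$. Near a general point of the arc, Theorem 3.1 applies to the non-constant $\xi_j$, and shows that they are algebraically independent over $\mathbb C(w)$.

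If some $\xi_j$ is non-constant, the Zariski closure of the arc is therefore a union of lines parallel to the $\xi_j$-axis. If all are constant, then by (A1) the closure is a set $\{\xi\}\times wH$ with $\dim H>0$. The closure lies in $V$ and meets $V^0$, so both cases contradict the choice of $V^0$. This proves the Claim and the theorem. ∎

**Final remarks.**

1. We have not treated irrational $\alpha,\beta$. Lemma 2.1 does not use rationality, but the arguments of §4 depend on it throughout.

2. The proof gives no explicit bound for the degrees of the nodes occurring in the equations $x_j=\text{const}$. Such a bound, by this method, would require an effective counting theorem for the family $Z_{\mathbf n}$.
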